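# Localized disturbances of a compressible fluid blow up at all amplitudes but one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the classical and relativistic Euler equations in three space dimensions, for smooth compactly supported perturbations of a non-vacuum constant state. We prove that, for every nonzero profile, all nonzero amplitudes except at most one lead to blow-up in finite time. No smallness, symmetry, sign condition or irrotationality is assumed, and the one exception can occur. We also prove blow-up whenever the excess mass is nonnegative (for relativistic fluids, when the background sound speed is at most $1/\sqrt3$), and for all spherically symmetric data.

## 1. Introduction

### Setting

We consider, on $\mathbb R^3$,
$$\partial_te+\operatorname{div}\mathsf m=0,\qquad \partial_t\mathsf m+\operatorname{div}(\mathsf m\otimes u)+\nabla p=0,\qquad p=k^2\rho^\gamma, \tag{1.1}$$
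in two cases.

* **Classical.** Here $\gamma>1$, $e=D=\rho$, $\mathsf m=\rho u$ and $z=u$. A state is admissible if $\rho>0$.
* **Relativistic**, with light speed 1. Here $\gamma\ge1$, and a state is admissible if $\rho>0$, $|u|<1$ and $p'(\rho)<1$. Put $\Gamma=(1-|u|^2)^{-1/2}$, let $dn/n=d\rho/(\rho+p)$, and let $h=(\rho+p)/n$. Then
$$e=(\rho+p)\Gamma^2-p,\qquad \mathsf m=(\rho+p)\Gamma^2u,\qquad D=n\Gamma,\qquad z=h\Gamma u .$$

In both cases $\partial_tD+\operatorname{div}(Du)=0$. The flow is *irrotational* if $\operatorname{curl}z=0$.

Fix an admissible state $(\bar\rho,0)$, with sound speed $c=\sqrt{p'(\bar\rho)}$. Bars denote values at this state, and $n$ is normalized by $\bar h=1$. Write $U=(\rho-\bar\rho,u)$. A *disturbance* is an admissible initial datum with $U\in C_c^\infty$ and $U\not\equiv0$. It *blows up* if its smooth admissible solution has finite lifespan. In that case the gradient becomes unbounded or the solution leaves every compact set of admissible states [M, PS].

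We use the conserved variables
$$V=(\sigma,m),\qquad \sigma=2(D-\bar D)-(e-\bar e),\qquad m=\mathsf m/c .$$
In the classical case $V=(\rho-\bar\rho,\rho u/c)$. In the relativistic case $\sigma=\rho-\bar\rho+O(|U|^2)$.

### Previous results

In one dimension, large data blow up exactly when they contain compression. This is due to Chen–Pan–Zhu [CPZ] in the classical case and to Athanasiou–Zhu [AZ] in the relativistic case. The three-dimensional blow-up theorems of [AZ] require vacuum. Away from vacuum, the main known results in three dimensions are the following.

* Sideris [S] proved blow-up for nonnegative excess mass together with large radial momentum, and also under sign conditions near the front. Relativistic versions with large radial momentum are in [GT, PS]. The theorem of Pan–Smoller [PS] assumes $c^2<1/3$.
* Shock formation is known for various open sets of compressive data [C, CM, LS, BSV].
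* Klainerman, Wang, Yang and Yu [KWYY] recently removed the compression hypothesis for *small irrotational* classical data. For each nonzero profile, all sufficiently small amplitudes produce a shock, and they determine the asymptotic lifespan. They conjecture an analogous small-data result with vorticity and entropy.

Some localization is necessary, since data with $1/r$ tails can have global solutions [ASY].

### New results

All three theorems hold for both systems.

**Theorem 1.** *Let $V_0\in C_c^\infty(\mathbb R^3;\mathbb R^4)$ with $V_0\not\equiv0$. For all $\lambda\ne0$, with at most one exception, every disturbance with $V=\lambda V_0$ blows up. For some $V_0$ an exception occurs.*

**Theorem 2.** *In the relativistic case assume $c^2\le1/3$. Every disturbance with*
$$N:=\int(D-\bar D)\,dx\ge0$$
*blows up. In particular this holds for constant initial density and any nonzero admissible velocity field in $C_c^\infty$.*

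*In the classical case with $\gamma\le5/3$, it suffices that the excess energy*
$$\mathcal E=\int\Big(\tfrac12\rho|u|^2+\frac{p-\bar p}{\gamma-1}\Big)dx$$
*be positive. For $\gamma=5/3$ there are global solutions with $\mathcal E=0$.*

**Theorem 3.**

(a) *Every spherically symmetric disturbance blows up.*

(b) *There is $\epsilon_1>0$ such that every irrotational disturbance supported in the unit ball with $\|U\|_{H^7}\le\epsilon_1$ blows up.*

(c) *Every irrotational disturbance, of any size, either blows up or satisfies*
$$\liminf_{t\to\infty}t^{17-j}\|\nabla^jU(t)\|_{L^\infty}>0\qquad\text{for all }j\ge7 .$$
*In particular, none generates a global solution that is bounded in $C^{18}$.*

Unlike [KWYY], we do not identify the type of singularity or the lifespan. We do not treat variable entropy. We expect that the second alternative in (c) never occurs, but we do not prove this.

### Method

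A large smooth solution is small near the edge of its support; this observation is also used in [S, DKM]. There it is approximated by Burgers' equation, as in the work of John and Hörmander [J2, H2].

We show that the Burgers profile of a *global* solution vanishes. A rarefaction is impossible because its energy would be unbounded. A compression is impossible because of a Hamilton–Jacobi inequality (Lemma 4.1) that uses only conservation of energy, so we never need to follow the solution up to a shock. The vanishing of the profile equates a linear functional of the data with a positive, essentially quadratic one. This can hold for only one nonzero amplitude.

## 2. Structure of the equations

From now on we replace $t$ by $ct$, so that the background sound speed is 1. Implicit constants may depend on $k,\gamma,\bar\rho$.

**Lemma 2.1.** *Smooth solutions satisfy*
$$\partial_t\sigma+\operatorname{div}(m+b)=0,\qquad \partial_tm+\nabla\sigma+\operatorname{div}\Theta=0, \tag{2.1}$$
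*where $b$ and $\Theta$ are smooth rotation-covariant functions of the state. There is a conserved density $\eta$, comparable to $|U|^2$ near $U=0$, such that for all admissible states*
$$\eta\gtrsim\min(|U|^2,1),\qquad |b|+|\Theta|\lesssim\eta,\qquad |V|\lesssim\sqrt\eta+\eta . \tag{2.2}$$
*For $\omega\in S^2$, the function $G_\omega=b\cdot\omega+\Theta(\omega,\omega)$ satisfies*
$$G_\omega\ge0,\qquad |\sigma|+|m\cdot\omega|\lesssim\sqrt{G_\omega}+\eta . \tag{2.3}$$

*Proof.* In the classical case put $\Pi=p-\bar p-c^2(\rho-\bar\rho)$. Then
$$b=0,\qquad c^2\Theta=\rho u\otimes u+\Pi\,\mathrm{Id},\qquad \eta=\tfrac12\rho|u|^2+\frac{\Pi}{\gamma-1}.$$
The claims follow from the strict convexity of $p$.

In the relativistic case put $\alpha=n/h$ and $\zeta=h\Gamma-1$. We have
$$dp=\alpha h\,dh,\qquad \frac{d\alpha}{dp}=\frac1{h^2}\Big(\frac1{p'(\rho)}-1\Big).$$
Thus $\alpha$ is an increasing function of $p$ with negative second derivative, and its slope at $\bar p$ is $(1-c^2)/c^2$. Take $\eta=(e-\bar e)-(D-\bar D)$. Direct computation gives
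$$\sigma=(\alpha-\bar\alpha)+(p-\bar p)-\alpha\zeta^2,\qquad b=-\tfrac2c\alpha\zeta z,\qquad c^2\Theta=\alpha z\otimes z+(p-\bar p-c^2\sigma)\mathrm{Id},$$
$$\eta=\tfrac\alpha2(\zeta^2+|z|^2)+\int_h^1\big(\alpha(s)-\alpha(h)\big)s\,ds,$$
$$c^2G_\omega=\alpha(z\cdot\omega-c\zeta)^2+\big[(1-c^2)(p-\bar p)-c^2(\alpha-\bar\alpha)\big].$$
In the integral, $\alpha$ is regarded as a function of $h$. The integral is nonnegative and strictly increases as $h$ moves away from 1. This gives the lower bound on $\eta$. The bracket is nonnegative, and is comparable to $(\rho-\bar\rho)^2$ near $\bar\rho$. Hence $G_\omega\ge0$, and the remaining inequalities hold near $U=0$.

Finally, $V$, $b$ and $\Theta$ are $O(1+\alpha+\alpha\zeta^2)$. This is $O(1+\eta)$, because $\alpha$ is bounded for $h\le2$, while $\zeta\ge1$ for $h\ge2$. So the inequalities also hold away from $U=0$. ∎

Let $E=\int\eta\,dx$. It is conserved, and positive for a disturbance. Let $R(t)$ be the radius of the smallest ball about the origin containing $\operatorname{supp}U(t)$. Finite speed of propagation ([S], [PS, Lemma 2.3]), applied in both time directions, gives
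$$|R(t)-R(s)|\le|t-s|. \tag{2.4}$$

Near $U=0$, $V$ is a coordinate on the space of states. There (2.1) takes the form
$$\partial_tV+M^j(V)\partial_jV=0,$$
with positive symmetrizer $S(V)=\eta''(V)$. Its linear part is the acoustic system.

## 3. Half-spaces and the proof of Theorem 2

Put $W_\omega=\sigma+m\cdot\omega$. By (2.1), the flux of $W_\omega$ in the direction $\omega$ is $W_\omega+G_\omega$. Therefore
$$I(t,q,\omega):=\int_{x\cdot\omega>t+q}W_\omega\,dx\qquad\text{satisfies}\qquad \partial_tI=\int_{x\cdot\omega=t+q}G_\omega\,dS\ge0 . \tag{3.1}$$
For bounded $q$ and $t\ge1$ we have two elementary facts:
$$\big|\{x: |x|\le R(t),\ x\cdot\omega>t+q\}\big|\lesssim t,\qquad \sup_{|x|\le R(t)}\big|\{\omega:x\cdot\omega>t+q\}\big|\lesssim t^{-1}. \tag{3.2}$$

The next argument is of the type introduced by John [J1] and Sideris [S].

**Lemma 3.1.** *If a disturbance has a global solution, then $I\le0$ for all $t,q,\omega$.*

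*Proof.* Suppose not. By continuity and (3.1), there are $q$, an open set $O\subset S^2$ and $\delta>0$ such that $\int_OI(t,q,\omega)\,d\omega\ge\delta$ for all large $t$. Set
$$J(t)=\int_O\int(x\cdot\omega-t-q)_+W_\omega\,dx\,d\omega,\qquad\text{so that}\qquad J'=\int_O\int_{x\cdot\omega>t+q}G_\omega\,dx\,d\omega .$$
By (2.3), (3.2) and Cauchy–Schwarz,
$$\delta+|J|\lesssim\int_O\int_{x\cdot\omega>t+q}|W_\omega|\,dx\,d\omega\lesssim(tJ')^{1/2}+E/t .$$
Thus $J'\gtrsim(1+J^2)/t$ for large $t$. This makes $\arctan J$ unbounded, which is impossible. ∎

*Proof of Theorem 2.* Suppose the solution is global, and let $\langle\cdot\rangle$ denote the mean over $\omega\in S^2$. By Lemma 3.1,
$$\Big\langle\int\varphi(x\cdot\omega)W_\omega\,dx\Big\rangle\le0 \tag{3.3}$$
for every nondecreasing $C^1$ function $\varphi$ with $\varphi(-\infty)=0$.

*Classical case.* For $\delta>0$ let $\Psi(t)=\langle\int e^{\delta(x\cdot\omega-t)}W_\omega\,dx\rangle$, which is nonpositive. Put $\gamma_*=\min(2/3,\gamma-1)$. Since $G_\omega=G_{-\omega}\ge0$ and $\cosh\ge1$,
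$$\Psi'=\delta\Big\langle\int e^{\delta(x\cdot\omega-t)}G_\omega\,dx\Big\rangle\ge\frac{\delta e^{-\delta t}}{c^2}\int\big(\tfrac13\rho|u|^2+\Pi\big)dx\ge\delta e^{-\delta t}\,\frac{\gamma_*E}{c^2}.$$
Integrate over $t\ge0$ and let $\delta\to0$. Since $\Psi(0)\to N$, we get
$$c^2N\le-\gamma_*E<0 .$$
If $\gamma\le5/3$, this says that $\mathcal E=E+c^2N/(\gamma-1)\le0$.

*Relativistic case.* We have $e=\rho+\alpha|z|^2$ and $\sigma=e-\bar e-2\eta$. Hence $\int(e-\bar e)=N+E$ and $\int\sigma=N-E$. Since $c^2\le1/3$ and $p$ is convex,
$$\frac d{dt}\int x\cdot m=\frac1{c^2}\int\big(\alpha|z|^2+3(p-\bar p)\big)\ge3(N+E),\qquad \frac d{dt}\int(e-\bar e)|x|^2=2\int x\cdot m .$$
Together with (2.4), this gives $\int\sigma|x|^2\ge(3N+E)t^2-O(t)$. Apply (3.3) with $\varphi(s)=(s+L)_+^2$, where $L=t+R(0)$:
$$0\ge\tfrac13\int\sigma|x|^2+L^2\int\sigma+\tfrac23L\int x\cdot m\ge\big(4N+\tfrac43E\big)t^2-O(t).$$
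Hence $N\le-E/3<0$.

The example with $\mathcal E=0$ is given at the end of §6. ∎

## 4. A Hamilton–Jacobi inequality for large solutions

In §§4–5, $U$ is a smooth solution on $[1,\infty)\times\mathbb R^3$ with $R(1)\le2$. We write $x=r\omega$ and $\tau=\log t$. With this choice of $\omega$, put
$$W=\sigma+m\cdot\omega,\qquad \underline W=\sigma-m\cdot\omega,\qquad m^\perp=m-(m\cdot\omega)\omega,\qquad G=G_\omega .$$

Let $\mathcal H\ge0$ be the Hessian of $G$ at $V=0$, and let $\mathbf r=\frac12(1,\omega)$. By rotation covariance there are constants $a,a'$ with
$$\mathcal H(\mathbf r,V)=aW+a'\underline W .$$
By (2.3), $a=\mathcal H(\mathbf r,\mathbf r)>0$.

For small $|s|$ and *every* admissible state,
$$G\ge s(aW+a'\underline W)-\tfrac a2s^2-C|s|^{1/2}\eta . \tag{4.1}$$
Indeed, if $|U|\le|s|^{1/2}$, this follows from Taylor's formula and $\mathcal H(V-s\mathbf r,V-s\mathbf r)\ge0$. Otherwise $\eta\gtrsim|s|$, so $|s||V|\lesssim|s|^{1/2}\eta$ by (2.2), and we use $G\ge0$.

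Define
$$w=aW,\qquad F(t,y,\omega)=-\int_y^\infty t\,w\big(t,(t+y')\omega\big)\,dy' .$$
Let $t_1$ be large, let $\tau_1=\log t_1$, and fix $\omega_0\in S^2$. Choose two smooth functions whose derivatives are bounded by powers of $\tau_1$:

* a nondecreasing $\chi$, equal to 0 on $(-\infty,\tau_1^{-5}]$ and to 1 on $[2\tau_1^{-5},\infty)$;
* a function $\mu\ge0$ on $S^2$ of integral 1, supported within distance $\tau_1^{-7}$ of $\omega_0$.

Set
$$\bar F(t,y)=\iint F(t,y+y',\omega)\,\chi'(y')\mu(\omega)\,dy'd\omega .$$
The following lemma is an averaged form of $F_\tau+\frac12F_y^2\le0$. It requires no smallness.

**Lemma 4.1.** *Let $t_1\le t_2\le t_1^4$, $\Delta=\log(t_2/t_1)$, $|y_1|\le\tau_1$ and $|\beta|\le1$. Then*
$$\bar F(t_2,y_1+\beta\Delta)\le\bar F(t_1,y_1)+\tfrac12\beta^2\Delta+C_E\,t_1^{-1/4}.$$

*Proof.* Let $y(t)=y_1+\beta\log(t/t_1)$, and put
$$\varphi=\chi(r-t-y(t))\mu(\omega),\qquad \varphi'=\partial_r\varphi .$$
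In this proof $\tilde O$ allows powers of $\tau_1$ and dependence on $E$. Call a quantity *negligible* if its integral over $[t_1,t_2]$ is $O_E(t_1^{-1/4})$.

The functions $\varphi$ and $U$ overlap only in the shell $t-4\tau_1\le r\le t+1$. On this shell $\int|V|\,dx=\tilde O(t)$, by (2.2). For a scalar $f$ and a vector field $\mathbf f$, (2.1) gives
$$\frac d{dt}\int(f\sigma+\mathbf f\cdot m)=\int\Big(\sigma(f_t+\operatorname{div}\mathbf f)+m\cdot(\mathbf f_t+\nabla f)+b\cdot\nabla f+\Theta:\nabla\mathbf f\Big). \tag{4.2}$$

Let $\psi$ be either $\varphi$ or $\varphi'$, and let $\Psi=\int_0^r\psi\,dr'$. Taking $(f,\mathbf f)=r^{-2}\Psi\,(1,-\omega)$ in (4.2) gives
$$\frac d{dt}\int r^{-2}\Psi\underline W=-2\int r^{-2}\psi\underline W+\tilde O(t^{-2}).$$
The integral on the left is $\tilde O(t^{-1})$. So $\int r^{-2}\psi\underline W$ is negligible. In the same way, the choice $f=0$, $\mathbf f=r^{-2}\int_0^r\nabla_\omega\varphi\,dr'$ shows that $\int r^{-2}\nabla_\omega\varphi\cdot m$ is negligible.

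Now take $(f,\mathbf f)=r^{-1}\varphi\,(1,\omega)$:
$$\frac d{dt}\int\frac{\varphi W}r=\int\frac{\varphi'}r\Big(G-\frac\beta tW\Big)+\int\frac{\varphi\underline W+\nabla_\omega\varphi\cdot m}{r^2}+\tilde O(t^{-2}).$$
The second integral is negligible. In the first, apply (4.1) with $s=\beta/(at)$. The resulting $\eta$ term is $\tilde O(t^{-3/2})$. The resulting $\underline W$ term is negligible, because $1/(tr)=r^{-2}+\tilde O(t^{-3})$. Since $\int r^{-1}\varphi'\,dx=t+O(\tau_1)$, we obtain
$$\frac d{dt}\int\frac{\varphi W}r\ge-\frac{\beta^2}{2at}+\text{negligible terms}.$$
Finally,
$$\bar F(t,y(t))=-a\int\frac{t\varphi W}{r^2}\,dx=-a\int\frac{\varphi W}r\,dx+\tilde O(t^{-1}).$$
Integrating in time proves the lemma. ∎

## 5. A global solution emits no sound from its edge

**Proposition 5.1.** *There are $\epsilon_0,C>0$, depending only on $k,\gamma,\bar\rho$, with the following property. Let $U$ be a smooth solution on $[1,\infty)\times\mathbb R^3$ with $R(1)\le2$ and*
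$$\|U(1)\|_{H^7(r>1)}\le\epsilon,\qquad 0<\epsilon\le\epsilon_0 .$$
*Then*
$$|V|+|\nabla V|\le C\epsilon\,t^{-5/4}\qquad\text{in }\ \mathcal D=\{t\ge1,\ r\ge t+3\sqrt\epsilon\}.$$

Nothing is assumed about the size of the data in $r<1$. The point is that the decay is faster than the rate $t^{-1}$ of a sound wave.

We choose small constants in the order $\nu,\theta,\epsilon_0$. The notation $O_j(\cdot)$ bounds a function and its $(r,\omega)$ derivatives of order at most $j$. We write $t^{s+}$ for $t^{s+C\nu}$ with an absolute constant $C$. Finitely many such exponents occur, and $\nu$ is fixed so that each $C\nu$ is at most $1/8$.

### Step 1. The Burgers approximation

For labels $q\ge0$, define $X(t,q,\omega)$ by
$$\partial_tX=1+w(t,X\omega)+\sqrt\epsilon\,t^{-3/2},\qquad X(1,q,\omega)=1+q .$$
Let $\Lambda(V,\mathbf n)$ be the largest eigenvalue of $\mathbf n_jM^j(V)$.

Call a pair $(q,T)\in[0,1]\times[1,\infty)$ *good* if $X(\cdot,q,\cdot)$ exists up to time $T$ and the following hold for $1\le t\le T$.

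1. On $\Sigma_t=\{r\ge X(t,q,\omega)\}$, the state lies in the neighbourhood where $V$ is a coordinate, and
$$t\big(|V|+|\partial_rV|+t^{-\nu}|\nabla_\omega V|\big)\le\theta .$$
2. On $\partial\Sigma_t$ we have $|\nabla_\omega X|\le t^\nu$ and $\partial_tX\ge\Lambda(V,\omega-X^{-1}\nabla_\omega X)$.

Condition 1 implies $\partial_tX\ge1/2$. It also implies that $r\simeq t$ and $|r-t|\lesssim1+\tau$ on $\Sigma_t\cap\operatorname{supp}U$. The good pairs form a closed set. Every pair $(1,T)$ is good, since $U=0$ for $r\ge t+1$.

Define $A$, $B$ and $g$, as functions of $(t,q,\omega)$, by
$$A=t\,w(t,X\omega),\qquad X=t+B+\tau A,\qquad g=A_q/B_q .$$
Note that $A=g=0$ for $q\ge1$.

**Lemma 5.2.** *Let $(q_0,T)$ be good. For $t\le T$ and $q\ge q_0$, with norms taken in $(q,\omega)$,*
$$\|A\|_{C^3}+\|B-q-2\sqrt\epsilon(1-t^{-1/2})\|_{C^3}+\|g\|_{C^2}\lesssim\epsilon, \tag{5.1}$$
$$\|\partial_tA\|_{C^3}+|\partial_tB_q|+|\partial_tg|\lesssim\epsilon t^{-5/4},\qquad |\partial_tB|\lesssim t^{-5/4}, \tag{5.2}$$
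$$1+\tau g>0,\qquad t\,\partial_rw=\frac g{1+\tau g}. \tag{5.3}$$
*Condition 2 holds strictly for all these labels. There is $\theta'>0$, independent of $\epsilon$, such that condition 1 holds strictly wherever $|t\partial_rw|\le\theta'$.*

*Proof. Energy estimate.* Give $\mathbb R\times S^2$ the metric $\mathfrak g_t=dr^2+t^{2\nu}d\omega^2$. By condition 2, $\Sigma_t$ lies above a graph with Lipschitz constant at most 1. By Stein's extension theorem, the Sobolev and Gagliardo–Nirenberg–Moser inequalities hold on $(\Sigma_t,\mathfrak g_t)$ with uniform constants.

Let $\Omega$ denote the Lie derivatives along the three rotation fields. These and the Cartesian derivatives $\partial$ commute with the acoustic system. Put
$$\mathcal N^2=\sum_{|i|+|j|\le7}t^{-2\nu|j|}\int_{\Sigma_t}S(V)\,\partial^i\Omega^jV\cdot\partial^i\Omega^jV\,dx .$$
Then $\mathcal N\simeq t^{1-\nu}\|V\|_{H^7(\Sigma_t,\mathfrak g_t)}$.

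In the energy identity, the boundary terms are nonpositive by condition 2. So are the terms coming from the weights. The commutator terms are at least quadratic in $V$. Each contains at most eight derivatives in total, at most seven on one factor, and at most $|j|$ rotations. Moser's inequality therefore gives
$$\mathcal N'\le C\|V\|_{W^{1,\infty}(\Sigma_t,\mathfrak g_t)}\,\mathcal N\le C\theta\,t^{-1}\mathcal N .$$
Take $C\theta\le\nu$. Then $\mathcal N\lesssim\epsilon t^\nu$, and Sobolev's inequality gives $V=O_5(\epsilon t^{-1+})$.

*Transport equations.* In polar coordinates, (2.1) gives
$$(\partial_t-\partial_r)\underline W,\quad \partial_tm^\perp\ =\ O\big(r^{-1}|V|+r^{-1}|\nabla_\omega V|+|V||\partial_rV|\big), \tag{5.4}$$
$$(\partial_t+\partial_r)W+\frac Wr+\partial_rG=\frac{\underline W-\operatorname{div}_\omega m^\perp}r+O\big(r^{-1}|V||\nabla_\omega V|\big). \tag{5.5}$$
The error terms are smooth expressions of the indicated form and may be differentiated.

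Integrate (5.4) backward along $r+t=\text{const}$ and $r=\text{const}$, respectively. These lines stay in the region. They reach $r=t+1$ or $t=1$ within time $O(1+\tau)$, and all times on them are comparable. Hence
$$\underline W,\ m^\perp=O_4(\epsilon t^{-2+}). \tag{5.6}$$
It follows that $G=\frac a2W^2+O_4(\epsilon t^{-3+})$. So (5.5) becomes
$$\big(\partial_t+(1+w)\partial_r\big)(tw)=O_3(\epsilon t^{-2+}).$$

We have $|\partial_rw|\le C\theta/t\le\nu/t$. By Gronwall's inequality and induction, the $(q,\omega)$ derivatives of $X$ of orders one to three are $O(t^{0+})$. The chain rule now gives
$$\|\partial_tA\|_{C^3}\lesssim\epsilon t^{-3/2+}.$$
Also $\partial_tB=\sqrt\epsilon\,t^{-3/2}-\tau\partial_tA$. These two facts prove (5.1) and (5.2). Since $0<X_q=B_q(1+\tau g)$, we obtain (5.3).

*Strict inequalities.* By (5.1), $|\nabla_\omega X|\lesssim\epsilon(1+\tau)$, which is less than $t^\nu$. The eigenvalue $\Lambda(0,\mathbf n)=|\mathbf n|$ is simple. At $\mathbf n=\omega$, its first variation in $V$ is $\mathcal H(\mathbf r,V)$. By (5.6),
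$$\Lambda(V,\omega-X^{-1}\nabla_\omega X)=1+w+O(\epsilon t^{-2+})<\partial_tX .$$
Finally,
$$\nabla_\omega(tw)=\nabla_\omega A-t\,\partial_rw\,\nabla_\omega X=O\big(\epsilon(1+\tau)\big). \tag{5.7}$$
So the left side of condition 1 is at most $C_0|t\partial_rw|+C\epsilon$. Take $\theta'=\theta/(2C_0)$. ∎

Consequently, if a pair is good and $|t\partial_rw|\le\theta'$ throughout its region, then all nearby pairs are good.

### Step 2. There is no compression

**Claim.** *For all large $t_1$, the pair $(0,t_1)$ is good and $g(t_1,\cdot,\cdot)\ge-1/(2\tau_1)$.*

Let $q_1\in[0,1]$ be the least label such that $(q_1,t_1)$ is good and $g(t_1,q,\cdot)\ge-1/(2\tau_1)$ for all $q\ge q_1$. On the corresponding region, (5.2) gives $1+\tau g\ge\frac12-C\epsilon$. Thus $|t\partial_rw|\lesssim\epsilon$ there, and nearby pairs are good.

Suppose that $q_1>0$. By minimality,
$$\min_\omega g(t_1,q_1,\omega)=-\frac1{2\tau_1}.$$
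We show that this contradicts Lemma 4.1 when $t_1$ is large.

*Choice of a characteristic.* Define
$$\kappa(q)=\max\{-g(t_1,q',\omega):\ q\le q'\le1,\ \omega\in S^2\}.$$
This function is nonincreasing and $C\epsilon$-Lipschitz on $[q_1,1]$, and it falls from $1/(2\tau_1)$ to 0. So it has a point of differentiability $q_0$ with
$$\kappa_0:=\kappa(q_0)\in\Big[\frac1{4\tau_1},\frac1{3\tau_1}\Big],\qquad -\kappa'(q_0)\ge\frac1{12\tau_1}.$$
Since $\kappa'(q_0)<0$, the maximum defining $\kappa_0$ is attained at a point $(q_0,\omega_0)$. The function $-g(t_1,\cdot,\omega_0)$ touches $\kappa$ from below at $q_0$. Hence $g_q(t_1,q_0,\omega_0)\ge1/(12\tau_1)$.

Put $K=2/\theta'$ and $\ell=2000K/\tau_1$. For small $\epsilon_0$, the Lipschitz bound on $\kappa$ gives $q_0-\ell\ge q_1$, and the bound $|g_{qq}|\lesssim\epsilon$ gives
$$g(t_1,q_0-s,\omega_0)\le-\kappa_0-\frac s{24\tau_1}\qquad(0\le s\le\ell). \tag{5.8}$$

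Let $\tau_2=1/\kappa_0-K$ and $t_2=e^{\tau_2}$. Then $2\tau_1\le\tau_2\le4\tau_1$. We check that $(q_0,t_2)$ is good.

Suppose $(q_0,T)$ is good, with $t_1\le T\le t_2$. By (5.2), $g\ge-\kappa_0-Ct_1^{-1/4}$ for $q\ge q_0$ and $t_1\le t\le T$. Where $g<0$, (5.3) gives
$$|t\partial_rw|=\frac1{|g|^{-1}-\tau}\le\frac1{K-o(1)}\le\theta' .$$
Where $g\ge0$, it gives $|t\partial_rw|\le g\lesssim\epsilon$. By continuity in $T$, the pair $(q_0,t_2)$ is good.

*The characteristic is overtaken.* Freeze $A$ and $B$ at $t=t_1$, $\omega=\omega_0$. For $i=1,2$ put
$$Y_i(q)=B(q)+\tau_iA(q),\qquad \Phi_i(q)=-\int_q^1AY_i'\,dq'=-\int_q^1AB_q\,dq'+\tfrac12\tau_iA(q)^2 .$$
Let $\Delta=\tau_2-\tau_1$ and $y_2=Y_2(q_0)$. Consider the Hopf–Lax expression
$$H(q)=\Phi_1(q)+\frac{(y_2-Y_1(q))^2}{2\Delta}.$$
It satisfies
$$H(q_0)=\Phi_2(q_0),\qquad H'(q)=\Delta^{-1}Y_1'(q)\big(Y_2(q)-y_2\big).$$

On $[q_0-\ell,q_0]$ we have $\frac12\le B_q\le2$ and $\frac14\le Y_1'\le2$. By (5.8),
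$$Y_2'(q_0-s)\le\frac{2K}{\tau_1}-\frac s{24},\qquad\text{and hence}\qquad Y_2(q_0-s)-y_2\ge\frac{s^2}{48}-\frac{2Ks}{\tau_1}.$$
Therefore
$$H(q_0)-H(q_0-\ell)\ge\frac1\Delta\int_0^\ell\Big(\frac{s^2}{192}-\frac{4Ks}{\tau_1}\Big)ds\ge\frac{K\ell^2}{\Delta\tau_1}\gtrsim\tau_1^{-4}. \tag{5.9}$$

*The contradiction.* Put $y_1=Y_1(q_0-\ell)$ and $\beta=(y_2-y_1)/\Delta$. Then $|y_1|\le\tau_1$ and $|\beta|\le1$.

Changing variables from $y$ to $q$ gives $F(t_1,y_1,\omega_0)=\Phi_1(q_0-\ell)$. At time $t_2$, (5.2) shows that the characteristic $(q_0,\omega_0)$ is located at $r-t=y_2+O(\tau_1t_1^{-1/4})$. It also shows that $F=\Phi_2(q_0)+O(\tau_1t_1^{-1/4})$ at that point.

Since $|\nabla_\omega X|\lesssim\tau_1$, the averages $\bar F(t_1,y_1)$ and $\bar F(t_2,y_2)$ only involve points in the regions of the good pairs $(q_1,t_1)$ and $(q_0,t_2)$, respectively. At those points $|F_y|\le1$ and, by (5.7), $|\nabla_\omega F|\lesssim\tau_1^2$. Hence
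$$\bar F(t_2,y_2)-\bar F(t_1,y_1)-\tfrac12\beta^2\Delta=H(q_0)-H(q_0-\ell)+O(\tau_1^{-5}).$$
By (5.9), this contradicts Lemma 4.1 for large $t_1$. The claim is proved.

### Step 3. There is no rarefaction

By Step 2, Lemma 5.2 holds for all $q\ge0$ and all times. So $A$ converges in $C^3$ to a limit $A_\infty$, with
$$\partial_qA_\infty\ge0,\qquad A_\infty(1,\cdot)=0 .$$
By conservation of energy,
$$E\gtrsim\int_{\Sigma_t}w^2\,dx\gtrsim\int_{S^2}\int_0^1A^2(B_q+\tau A_q)\,dq\,d\omega\ge-\frac\tau3\int_{S^2}A(t,0,\omega)^3\,d\omega .$$
Let $t\to\infty$. Since $A_\infty\le0$, we find $A_\infty(0,\cdot)=0$. By monotonicity, $A_\infty\equiv0$.

Now (5.2) gives $\|A\|_{C^3}\lesssim\epsilon t^{-1/4}$. It follows that
$$X_q=1+O(\epsilon),\qquad \nabla_\omega X=O(\epsilon),\qquad X(t,0,\omega)\le t+3\sqrt\epsilon .$$
Together with (5.6), this yields
$$V=O_1(\epsilon t^{-5/4})\qquad\text{for }r\ge X(t,0,\omega). \tag{5.10}$$
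This proves Proposition 5.1. ∎

## 6. Proof of Theorem 1

Suppose that two disturbances have global solutions $U,\tilde U$, and that $\tilde V=\lambda V$ initially, with $\lambda\ne0,1$. We derive a contradiction.

Since $U=0$ is an isolated zero of the map $U\mapsto V$, the two data have the same radius $R(0)$. For $r_0$ slightly less than $R(0)$, rescale both solutions by
$$U(t,x)\mapsto U\big(r_0(t-1),r_0x\big).$$
Let $\epsilon>0$ be the larger of their two $H^7(r>1)$ norms at $t=1$. As $r_0\uparrow R(0)$, we have $\epsilon\to0$ and
$$\epsilon\simeq\|V(1)\|_{H^7(r>1)} .$$
Every $C^j$ norm of the rescaled solutions on $1\le t\le2$ stays bounded. Constants below may depend on $\lambda$ and on the two solutions, but not on $r_0$. Proposition 5.1 applies to both solutions.

**A functional that is both linear and quadratic.** Here $\omega$ is again an independent variable. Put
$$Q[V]=\int_1^\infty\int_{S^2}\int_{x\cdot\omega>t+3\sqrt\epsilon}G_\omega(V)\,dx\,d\omega\,dt .$$
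By Proposition 5.1 and (3.2), $I(t,q,\omega)\to0$ as $t\to\infty$ for $q\ge3\sqrt\epsilon$. So (3.1) gives
$$Q[V]=-\int_{S^2}\int_{3\sqrt\epsilon}^\infty I(1,q,\omega)\,dq\,d\omega .$$
The right side is linear in the data. Hence
$$Q[\tilde V]=\lambda Q[V]. \tag{6.1}$$

The difference $Z=\tilde V-\lambda V$ vanishes at $t=1$. In $\mathcal D$ it solves the acoustic system with a source of size $O(\epsilon^2t^{-5/2})$. On the time slice $\mathcal D_t$, this source is supported in a set of volume $O(t^2)$. The energy estimate outside the cone gives $\|Z\|_{L^2(\mathcal D_t)}\lesssim\epsilon^2$. Moreover,
$$|G_\omega(\tilde V)-\lambda^2G_\omega(V)|\lesssim|Z|\big(|V|+|\tilde V|\big)+|V|^3+|\tilde V|^3 .$$
The integral of the right side over $\mathcal D_t$ is $O(\epsilon^3t^{-1/4})$. By (3.2), the integration in $\omega$ contributes a factor $t^{-1}$. Thus
$$Q[\tilde V]=\lambda^2Q[V]+O(\epsilon^3).$$
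Comparing with (6.1) and using $\lambda\ne\lambda^2$, we conclude that
$$Q[V]\lesssim\epsilon^3. \tag{6.2}$$

**The functional controls the data.** Let $\mathcal D'=\mathcal D\cap\{t\le2\}$ and $d=r-t-3\sqrt\epsilon$. For a point of $\mathcal D'\cap\operatorname{supp}V$, the directions $\omega$ that contribute to $Q$ form a cap of radius comparable to $\sqrt d$. The integral of $\sigma^2+(m\cdot\omega)^2$ over this cap is at least a constant times $d^2|V|^2$. By (2.3),
$$\sigma^2+(m\cdot\omega)^2\lesssim G_\omega+\epsilon^4 .$$
So (6.2) and $G_\omega\ge0$ give $\int_{\mathcal D'}d^2|V|^2\lesssim\epsilon^3$. Use this where $d\ge\epsilon^{1/3}$, and use $|V|\lesssim\epsilon$ elsewhere. The result is
$$\|V\|_{L^2(\mathcal D')}\lesssim\epsilon^{7/6}.$$

Interpolating with a sufficiently high $C^j$ norm gives $\|V\|_{L^\infty(\mathcal D')}\lesssim\epsilon^{8/7}$. At $t=1$, the remaining shell $1<r<1+3\sqrt\epsilon$ contributes $O(\epsilon^{5/4})$ to the $L^2$ norm. Hence $\|V(1)\|_{L^2(r>1)}\lesssim\epsilon^{8/7}$. Interpolating once more,
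$$\epsilon\lesssim\|V(1)\|_{H^7(r>1)}\lesssim\epsilon^{9/8}.$$
This is false as $\epsilon\to0$. So there is at most one exceptional amplitude.

**An exception occurs.** Gavrilov [G] constructed smooth compactly supported $v\not\equiv0$ and $\pi$ on $\mathbb R^3$ with
$$v\cdot\nabla v+\nabla\pi=0,\qquad \operatorname{div}v=0,\qquad v\cdot\nabla\pi=0 .$$
These give steady compressible flows; compare [FF]. Let $\delta>0$ be small.

* In the classical case, take $u=\delta v$ and define $\rho$ by $\int_{\bar\rho}^\rho p'(s)s^{-1}ds=\delta^2\pi$.
* In the relativistic case, take $z=\delta v$ and $h^2=1+2\delta^2\pi$.

In both cases $\rho$ and $|u|$ are constant along $v$, so $\operatorname{div}\mathsf m=0$. The momentum equation is Gavrilov's equation multiplied by $\delta^2\rho$ or $\delta^2\alpha$, respectively. These disturbances are therefore stationary. This completes the proof of Theorem 1. ∎

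For the classical example, testing the momentum equation with $x$ gives $\int\big(\rho|u|^2+3(p-\bar p)\big)=0$. When $\gamma=5/3$ this says that $\mathcal E=0$, as claimed in Theorem 2.

## 7. Proof of Theorem 3

We use Hörmander's unique continuation theorem [H1, Theorem 28.3.4]. For the flat wave operator it takes the following form.

> **(UC)** Let $\phi$ be smooth, with $|\Box\phi|\le C(|\phi|+|\partial\phi|)$ near a point $P\in\operatorname{supp}\phi$. Let $f$ be smooth with $df(P)\ne0$. Suppose that $f''(Y,Y)>0$ at $P$ for every null vector $Y\ne0$ with $df(Y)=0$. Then $f|_{\operatorname{supp}\phi}$ does not have a local maximum at $P$.

In the classical case put $\zeta=\frac12|u|^2+\int_{\bar\rho}^\rho p'(s)s^{-1}ds$. In the relativistic case keep $\zeta=h\Gamma-1$. Let
$$\vartheta=z\cdot dx-c^{-1}\zeta\,dt .$$
By the Euler equations, the contraction of $d\vartheta$ with the particle velocity $\partial_t+c^{-1}u\cdot\nabla$ vanishes. Hence $d\vartheta$ is transported by the flow, and it vanishes for irrotational data.

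Where $\vartheta=d\phi$, we have $V=c^{-1}\bar D\,(-\phi_t,\nabla\phi)+O(|\partial\phi|^2)$. The first equation of (2.1) then gives, on compact sets of states,
$$|\Box\phi|\lesssim|\partial\phi||\partial^2\phi| . \tag{7.1}$$

The next proposition is a unique continuation result from null infinity, in the spirit of [IK, ASS].

**Proposition 7.1.** *If $U\not\equiv0$ satisfies the hypotheses of Proposition 5.1, then*
$$\lim_{t\to\infty}\big(R(t)-t\big)\le3\sqrt\epsilon .$$

*Proof. Rapid decay.* Repeat the energy estimate of Lemma 5.2 at arbitrary order, with $\nu=0$. This is possible because $\nabla_\omega X$ is now bounded. The coefficient in the estimate is integrable in time, by (5.10). So $V=O_j(t^{-1})$ for every $j$. By interpolation with (5.10), $V=O_j(t^{-9/8})$ in $\mathcal D$ for every $j$.

Suppose that $V=O_j(t^{-1-s})$ in $\mathcal D$ for all $j$, with $s\ge1/8$. Then (5.4) gives $\underline W,m^\perp=O_j(t^{-2-s})$, and (5.5) gives
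$$(\partial_t+\partial_r)(tW)=O_j(t^{-2-s}+t^{-1-2s}).$$
Integrating from $t=\infty$ improves $s$ to $s+1/8$. Hence $V$ and all its derivatives decay faster than any power of $t$ in $\mathcal D$.

A particle in $\mathcal D\cap\{t>3\}$, traced backward, stays in $\mathcal D$ and reaches the undisturbed region. So $\vartheta=d\phi$ on $\mathcal D\cap\{t>3\}$, where $\phi=0$ for $r\ge t+1$ and $\phi$ decays rapidly with all its derivatives.

*Inversion.* Put $\xi=t+2-r$, $\bar\xi=t+2+r$ and $\xi_1=2-3\sqrt\epsilon$. Work in the region $\frac12\le\xi\le\xi_1$, $\bar\xi\ge10$. Note that $\xi\ge1$ on $\operatorname{supp}\phi$. Define
$$(\tilde t,\tilde x)=\frac{(-(t+2),x)}{\xi\bar\xi},\qquad \tilde\phi=\xi\bar\xi\,\phi .$$
Then
$$\tilde t-\tilde r=-1/\xi,\qquad \tilde t+\tilde r=-1/\bar\xi,\qquad \tilde\Box\tilde\phi=(\xi\bar\xi)^3\Box\phi .$$
By rapid decay, $\tilde\phi$ extends smoothly by zero across $\tilde t+\tilde r=0$. By (7.1) and the rapid decay of $\partial^2\phi$, the extension satisfies the inequality in (UC).

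Consider
$$f=\frac1\xi-\frac{10}{\bar\xi}=11\tilde r+9\tilde t .$$
A null vector annihilated by $df$ is not radial, so $f$ satisfies the hypothesis of (UC). If the compact set $\operatorname{supp}\tilde\phi$ is nonempty, the maximum of $f$ on it must therefore be attained where $\xi=\xi_1$ or $\bar\xi=10$. In either case $f\le1/\xi_1$.

Thus $1/\xi\le1/\xi_1+10/\bar\xi$ on the support. Letting $\bar\xi\to\infty$ proves the proposition. ∎

For a disturbance with a global solution, let
$$q_*=\lim_{t\to\infty}\big(R(t)-t\big).$$
This is a nonincreasing limit, by (2.4). After rescaling, Proposition 7.1 says the following. If $R(t_0)/2\le r_0<R(t_0)$ and $\epsilon:=\|U(t_0,r_0\,\cdot)\|_{H^7(r>1)}\le\epsilon_0$, then
$$t_0+q_*-r_0\le3r_0\sqrt\epsilon . \tag{7.2}$$

**Lemma 7.2.** *If an irrotational disturbance has a global solution, then $R(t)^2-t^2$ is convex. Moreover $q_*\ge-R(0)$, and*
$$0\le R(t)-t-q_*\le C/t\qquad\text{for large }t. \tag{7.3}$$

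*Proof.* There is a global potential $\phi$, vanishing for $r>R(t)$. Suppose $R^2-t^2$ is not convex. Then for some $\delta>0$ and $l\in\mathbb R$, the function $R^2-(1-\delta)t^2-lt$ has a local maximum at a positive time. So
$$f=|x|^2-(1-\delta)t^2-lt$$
has a local maximum on $\operatorname{supp}\phi$, at a point with $x\ne0$. For null $Y\ne0$ we have $f''(Y,Y)=2\delta(Y^0)^2>0$. This contradicts (UC).

By (2.4), the slopes of the convex function $R^2-t^2$ lie in $[-2R(0),2R(0)]$. They increase to $2q_*$, because $R-t=(R^2-t^2)/(R+t)$. So $q_*\ge-R(0)$, and $R^2-(t+q_*)^2$ is nonincreasing. This gives (7.3). ∎

In each of the following proofs, assume that the solution is global.

*Proof of (c).* For large $t_0$, take $r_0=t_0+q_*-1/t_0$. Either $\epsilon>\epsilon_0$ or (7.2) applies. In both cases $\epsilon\gtrsim t_0^{-4}$.

By (7.3), $R(t_0)-r_0\lesssim1/t_0$. Taylor expansion from the sphere $r=R(t_0)$ gives
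$$|\nabla^iU(t_0)|\lesssim t_0^{\,i-j}\|\nabla^jU(t_0)\|_\infty\qquad\text{for }r\ge r_0,\quad i\le7\le j .$$
The rescaled shell has volume $O(t_0^{-2})$. Hence
$$t_0^{-4}\lesssim\epsilon\lesssim t_0^{\,13-j}\|\nabla^jU(t_0)\|_\infty ,$$
which is (c). ∎

*Proof of (b).* By Lemma 7.2, $q_*\ge-1$. Choose $t_i\to\infty$ and $x_i\in\operatorname{supp}U(t_i)$ with $|x_i|=R(t_i)$, such that $x_i/|x_i|$ converges to some $\omega$. Then
$$|x_i+5\omega|-t_i\to q_*+5\ge4 .$$
Now apply (7.2) with the origin moved to $-5\omega$, and with $t_0=0$, $r_0=3$. It shows that this limit is at most $3+C\sqrt{\epsilon_1}$. This is a contradiction for small $\epsilon_1$. ∎

*Proof of (a).* A spherically symmetric flow is irrotational.

We first show that $t-R(t)$ is strictly increasing. Otherwise $R(t)-t$ equals a constant $q\ge q_*$ on some interval. There $R^2-t^2$ has slope $2q$, so convexity forces $q=q_*$. For $t_0$ in this interval, (7.2) reads
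$$R(t_0)-r_0\le3r_0\sqrt\epsilon .$$
This fails as $r_0\uparrow R(t_0)$, because $U(t_0)$ vanishes to infinite order at $r=R(t_0)$.

Now use the coordinates $\xi=t-r$ and $\bar\xi=t+r$. We have just shown that $\xi$ increases strictly along the front $r=R(t)$, and clearly $\bar\xi\to\infty$ along it. So there are points $P_1,P,P_2$ on the front, in this order, along which both coordinates strictly increase.

For small $\delta>0$, consider the rectangle
$$\xi(P_1)\le\xi\le\xi(P)+\delta,\qquad \bar\xi(P)-\delta\le\bar\xi\le\bar\xi(P_2).$$
It lies in $r>0$, between the times of $P_1$ and $P_2$. By (2.4), $\psi=r\phi$ vanishes on the sides $\xi=\xi(P_1)$ and $\bar\xi=\bar\xi(P_2)$. By (7.1),
$$|\psi_{\xi\bar\xi}|\le C\big(|\psi|+|\psi_\xi|+|\psi_{\bar\xi}|\big)$$
in the rectangle. Uniqueness for the Goursat problem gives $\psi=0$ there. But the rectangle is a neighbourhood of $P\in\operatorname{supp}U$, which is a contradiction. ∎
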